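\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\KR}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\large \bf Vortex dynamics for 2D Euler flows with measure vorticity, and confinement beyond logarithmic times}\\[2em]
{\bf Abstract:}
We study how closely, and for how long, a concentrated vorticity in a two-dimensional ideal fluid follows the Kirchhoff--Routh point vortex system. We show that stability in the $2$-Wasserstein distance requires no assumption on the integrability, the amplitude or the support of the vorticity. It holds, up to the first collision of the point vortices, for every weak solution whose vorticity is a measure with total variation not exceeding its initial value. We also prove that vortices of radius $\eps$, amplitude $O(\eps^{-2})$ and arbitrary shape remain confined around their centers for times of order $|\log\eps|^2$, as long as the centers stay apart. For general configurations, times beyond $|\log \eps|$ were previously known only for nearly circular vortices.
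\end{flushleft}

\section{Introduction}

This paper concerns the accuracy of the point vortex model for a planar ideal fluid. We consider a vorticity that is initially $\eps$-close to a finite sum of Dirac masses and ask two questions. What must be assumed for the solution of the Euler equations to follow the point vortices? And for how long does it remain concentrated?

The model is due to Helmholtz and Kirchhoff and, in the presence of boundaries, to Routh and Lin \cite{Lin}. Marchioro and Pulvirenti \cite{MP83,MP93} justified it for bounded vorticities supported in small discs; see also \cite{Mar88}. Caprini and Marchioro \cite{CM} allowed the amplitude to be any power of $\eps^{-1}$, and Butt\`a and Marchioro \cite{BM} reached times of order $|\log\eps|$. Ceci and Seis \cite{CS1} formulated the result as a stability estimate in the Wasserstein distance $W_2$, for separated vortices with a small unbounded part in $L^p$, $p>2$. In \cite{CS2} they allowed the $L^p$ norm to be any power of $\eps^{-1}$. These bounds serve to control the velocity, and thereby to keep the vortices apart. Guo \cite{Guo} treated bounded solutions with an additional small perturbation.

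Regarding the second question, the time $|\log \eps|$ is optimal for the distance to the point vortices, whose motion may be unstable \cite{Don1}. It has been conjectured, however, that each vortex stays concentrated around its own center for much longer; see \cite{BM} and the discussion in \cite{Meyer}. Longer times are known for special configurations, see for instance \cite{BM,DI,Don2}. For general configurations, Meyer \cite{Meyer} proved confinement for a power of $\eps^{-1}$, assuming that the vortices are circular up to an energy defect $O(\eps^b)$ with $b>2/3$. Cao and Wang \cite{CW} control most of the circulation for all times, for nearly circular vortices near certain stable equilibria. To our knowledge, nothing beyond $|\log\eps|$ was known when both the shapes and the configuration are general.

We answer the first question in Theorem \ref{T1}: the stability estimate of \cite{CS1,CS2} needs no hypothesis other than initial closeness. The vorticity may be a measure, the vortices may overlap, and they may carry any perturbation of total variation $\eps^2$. The estimate holds for every solution in a natural class, which matters in view of the recent preprints \cite{Choi,HQSZ} on nonuniqueness for unbounded vorticity. The proof never estimates the velocity. It compares the total variation of the vorticity with its integral against a single test function, which has a maximum at each positive vortex and a minimum at each negative one. Similar devices are the calibrations of Jerrard and Smets \cite{JS} and the dual certificates of super-resolution \cite{CF}.

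In Theorem \ref{T2} we show that initially separated vortices stay separated for a time that does not depend on any $L^p$ norm. Here we combine the same device with moments of high order. Such moments were used by Gamblin in the appendix of \cite{ISG}. The idea of keeping the convolution structure of their evolution, which makes velocity bounds unnecessary, is due to Cao, Fan and Wang \cite{CFW}, who treat nonnegative $L^1$ vorticity in the plane.

Theorem \ref{T3} addresses the second question. It gives confinement up to times $|\log\eps|^2$ for vortices of arbitrary shape and amplitude $O(\eps^{-2})$, and up to a power of $\eps^{-1}$ if the energy defect is $O(\eps^b)$ for any $b>0$. From \cite{Meyer} we take a distance function adapted to the streamlines and the use of the energy defect. The new ingredient is Lemma \ref{Lavg}: after averaging over the fast rotation, the growth of $W_2^2$ is driven by $W_1^2$ rather than by $W_2^2$. Conservation of energy makes $W_1$ much smaller than $W_2$ once a vortex begins to spread.

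Section \ref{S2} contains the setting and the statements, and Section \ref{S3} the proofs.

\section{Mathematical setting and results}\label{S2}

Let $\Omega$ be either $\R^2$ or a bounded smooth connected domain with finitely many holes. We consider the vorticity equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\grad\omega=0\quad\text{in }\Omega,\qquad \omega(0)=\bar\omega .
\end{equation}
If $\Omega$ is bounded, $u$ is tangent to $\partial \Omega$ and has prescribed circulations $\gamma_m$ around the holes. With $z^\perp=(-z_2,z_1)$ and $G(z)=-\frac1{2\pi}\log|z|$, the Biot--Savart law can be written as
\begin{equation}\label{BS}
u=-\grad^\perp\psi,\qquad \psi(x)=\int\big(G(x-y)+h(x,y)\big)\,d\omega(y)+\psi_0(x).
\end{equation}
Here $h$ is the regular part of the hydrodynamic Green function, and $\psi_0$ is a harmonic function determined by the $\gamma_m$. Both vanish if $\Omega=\R^2$. We use the classical facts that $h$ is symmetric, that $h$ is smooth on $\Omega\times\overline\Omega$ and $\psi_0$ on $\overline\Omega$, and that $h(x,x)\to-\infty$ as $x\to\partial\Omega$; see \cite{Lin,FG}. We set $K=-\grad^\perp G$ and write $u=K*\omega+u^b$.

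We fix nonzero intensities $a_1,\dots,a_N$ with signs $\sigma_1,\dots,\sigma_N$. For a configuration $Y=(Y_1,\dots,Y_N)$, let
\[
\Psi_i(x;Y)=\sum_{j\ne i}a_jG(x-Y_j)+\sum_{j}a_jh(x,Y_j)+\psi_0(x).
\]
The Kirchhoff--Routh system is
\begin{equation}\label{KR}
\dot Y_i=v_i(Y):=-\grad_x^\perp\Psi_i(Y_i;Y).
\end{equation}
By the symmetry of $h$, we have $a_iv_i=-\grad^\perp_{Y_i}\KR$, where
\[
\KR(Y)=\sum_{i<j}a_ia_jG(Y_i-Y_j)+\frac12\sum_{i,j}a_ia_jh(Y_i,Y_j)+\sum_ia_i\psi_0(Y_i).
\]
We fix $\delta\in(0,1]$ and call $Y$ \emph{separated} if its points are at distance at least $\delta$ from each other and from $\partial\Omega$. Unless stated otherwise, constants, including those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $\Omega$, $\delta$, the $a_i$ and the $\gamma_m$.

We use the symmetrized weak formulation of Delort and Schochet \cite{Delort,Schochet}. For a test function $\phi$, put
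\[
H_\phi(x,y)=\tfrac12\big(\grad\phi(x)-\grad\phi(y)\big)\cdot K(x-y)\quad\text{for }x\neq y,\qquad H_\phi(x,x)=0.
\]
This kernel is bounded. We write $\|\omega\|=|\omega|(\Omega)$. An \emph{admissible solution} is a weakly-$*$ continuous curve of finite signed measures on $\Omega$ with $\omega(0)=\bar\omega$ such that
\begin{equation}\label{weak}
\frac{d}{dt}\int\phi\,d\omega=\int\big(\partial_t\phi+u^b\cdot\grad\phi\big)\,d\omega+\iint H_\phi\,d\omega\,d\omega
\end{equation}
holds, in time-integrated form, for all smooth $\phi(t,x)$ with compact support in $[0,\infty)\times\Omega$, and such that
\begin{equation}\label{TV}
\|\omega(t)\|\le\|\bar\omega\|\quad\text{for all }t.
\end{equation}
The class contains all solutions considered in \cite{CS1,CS2} and, more generally, all solutions of \eqref{weak} that are transported by a flow. It contains the point vortex solutions. It also contains Delort's vortex sheet solutions, when the $L^1$ norms of the approximating data tend to $\|\bar\omega\|$.

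For a probability measure $\mu$, we have $W_2(\mu,\delta_y)^2=\int|x-y|^2\,d\mu$. In the spirit of \cite{PR}, we measure the distance from a signed measure $\omega$ to the point vortices by the \emph{excess}
\[
\Ex(\omega,Y)=\inf\bigg\{\sum_i|a_i|\,W_2(\mu_i,\delta_{Y_i})^2+\Big\|\omega-\sum_ia_i\mu_i\Big\|\bigg\},
\]
where the infimum is over probability measures $\mu_1,\dots,\mu_N$ on $\Omega$. The concentration hypothesis of \cite{CS1}, namely
\begin{equation}\label{conc}
\bar\omega=\sum_i\bar\omega_i,\qquad W_2\Big(\frac{\bar\omega_i}{a_i},\delta_{Y_i(0)}\Big)\le\eps,
\end{equation}
implies $\Ex(\bar\omega,Y(0))\lesssim\eps^2$.

\begin{theorem}\label{T1}
Let $Y$ solve \eqref{KR} and be separated on $[0,T)$, where $T\le\infty$. Then every admissible solution with $\Ex(\bar\omega,Y(0))\le1$ satisfies
\[
\Ex(\omega(t),Y(t))\lesssim e^{Ct}\,\Ex(\bar\omega,Y(0))\quad\text{for all }t\in[0,T).
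\]
\end{theorem}

Since $\delta$ is arbitrary, this covers any compact time interval before the first collision. Under \eqref{conc}, it gives weak convergence to $\sum_ia_i\delta_{Y_i(t)}$ at the rate $e^{Ct}\eps$ in the bounded Lipschitz distance. For vanishing initial excess, it says that point vortex solutions are unique among admissible solutions.

Condition \eqref{TV} cannot be dropped, because \eqref{weak} alone allows a point vortex to burst into three \cite{GP}. The exponential cannot be dropped either, as one sees by comparing two point vortex solutions near a hyperbolic equilibrium.

\begin{remark}
The proof applies to the Navier--Stokes equations in $\R^2$ with viscosity $\nu$. Indeed, \eqref{TV} holds, and \eqref{weak} only acquires the term $\nu\int\Delta\phi\,d\omega=O(\nu)$. Hence $\Ex(\omega(t),Y(t))\lesssim e^{Ct}(\Ex(\bar\omega,Y(0))+\nu t)$, without the $L^p$ assumption of \cite{CS3}.
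\end{remark}

If the vortices are initially apart, they keep their identity.

\begin{theorem}\label{T2}
Let $\bar\omega=\sum_i\bar\omega_i$, where the $\bar\omega_i/a_i$ are probability measures whose supports $S_i$ are compact and at distance at least $\delta$ from each other and from $\partial\Omega$. There are constants $C$ and $T_0>0$ with $C\sqrt{T_0}\le\delta/4$ such that, for $t\le T_0$, every admissible solution has the form $\omega(t)=\sum_i\omega_i(t)$, where the $\omega_i(t)/a_i$ are weakly continuous curves of probability measures and
\[
\spt\omega_i(t)\subset\big\{x:\dist(x,S_i)\le C\sqrt t\big\}.
\]
\end{theorem}

The rate $\sqrt t$ is optimal for a bound that is uniform in the data: two equal point vortices at distance $\ell$ in the plane make a quarter turn in a time of order $\ell^2$. Theorems \ref{T1} and \ref{T2} give the main theorem of \cite{CS1} with its integrability hypotheses deleted.

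\begin{cor}\label{C1}
Let $\Omega$ be bounded, let $Y$ be as in Theorem \ref{T1}, and let $\bar\omega$ be as in Theorem \ref{T2} and satisfy \eqref{conc}. Suppose that on $[0,T_1)\subset[0,T)$ an admissible solution is a sum of weakly continuous components with $\omega_i(0)=\bar\omega_i$, and that the $\omega_i(t)/a_i$ are probability measures whose supports have mutual distances at least $\delta/2$. This is always the case for $T_1=\min\{T_0,T\}$. Then
\[
W_2\Big(\frac{\omega_i(t)}{a_i},\delta_{Y_i(t)}\Big)\lesssim e^{Ct}\eps\quad\text{for all }t\in[0,T_1).
\]
\end{cor}

We turn to long times. As in \cite{BM,Meyer}, we now assume that the data are sharply concentrated:
\begin{equation}\label{sharp}
\bar\omega=\sum_i\bar\omega_i,\qquad \frac{\bar\omega_i}{a_i}\text{ is a probability density in }L^p\text{ supported in }B_\eps(\bar Y_i),
\end{equation}
for some $p\in(2,\infty]$. No bound on the norm is imposed. Let $\omega\in L^\infty_{\rm loc}([0,\infty);L^1\cap L^p)$ be any distributional solution of \eqref{euler}, \eqref{BS}. Its velocity is bounded on bounded time intervals and has Sobolev regularity. By the DiPerna--Lions theory \cite{DL}, see \cite[Section 2]{CS1}, the vorticity is transported by a measure preserving flow. Thus $\omega=\sum_i\omega_i$, where $\omega_i$ solves the transport equation with velocity $u$, and $\omega_i(t)$ is a rearrangement of $\bar\omega_i$. The centers of vorticity are $X_i(t)=a_i^{-1}\int x\,\omega_i(t,x)\,dx$.

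Following \cite{Meyer}, we define the \emph{energy defect} of the data by
\[
\D=\sum_i\Big(E(|\bar\omega_i|^*)-E(\bar\omega_i)\Big)\ge0,\qquad E(f)=\frac12\iint G(x-y)f(x)f(y)\,dx\,dy,
\]
where $f^*$ is the symmetric decreasing rearrangement. We set
\[
\kappa(t)=\min\big\{t,\sqrt{\D t}\big\}.
\]

\begin{theorem}\label{T3}
There is a constant $C$ with the following property. Assume \eqref{sharp}, that $X(t)$ is separated for $t\le T$, and that
\begin{equation}\label{time}
C\eps(1+T)^2e^{C\kappa(T)}\le1 .
\end{equation}
Then, for all $t\le T$ and all $i$,
\begin{align}
W_2\Big(\frac{\omega_i(t)}{a_i},\delta_{X_i(t)}\Big)&\le C\eps\sqrt{1+t}\;e^{C\kappa(t)},\label{W2long}\\
\sup_{x\in\spt\omega_i(t)}|x-X_i(t)|&\le C\sqrt{\eps(1+t)}\;e^{C\kappa(t)},\label{sptlong}\\
\big|\dot X_i(t)-v_i(X(t))\big|&\le C\eps^2(1+t)\,e^{C\kappa(t)}.\label{vellong}
\end{align}
\end{theorem}

\begin{cor}\label{C2}
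Assume \eqref{sharp}, and let $0<\beta<1/2$ and $0<\alpha<\min\{1/2,1-2\beta\}$. There is $c>0$, depending also on $\alpha$ and $\beta$, such that for small $\eps$,
\[
\spt\omega_i(t)\subset B_{\eps^\beta}(X_i(t))\quad\text{for }t\le\min\Big\{\frac{c\,|\log\eps|^2}{\D},\ \eps^{-\alpha}\Big\},
\]
as long as $X$ has remained separated. Moreover,
\begin{equation}\label{Dbound}
\D\lesssim\log\big(2+\eps^{2-2/p}\|\bar\omega\|_{L^p}\big).
\end{equation}
In particular, if $\|\bar\omega\|_{L^p}\lesssim\eps^{-2+2/p}$, the confinement lasts for a time of order $|\log\eps|^2$. For fixed distinct points $\bar Y_i\in\Omega$, the proviso on $X$ holds automatically, with a suitable $\delta$, if $N=1$, or if $\Omega=\R^2$ and all $a_i$ have the same sign.
\end{cor}

Under \eqref{sharp}, the bound $\|\bar\omega\|_{L^p}\lesssim\eps^{-2+2/p}$ follows from $\|\bar\omega\|_{L^\infty}\lesssim\eps^{-2}$, and also from the integrability hypothesis of \cite{CS1}. If $\D\lesssim\eps^b$, Theorem \ref{T3} reaches times of order $\eps^{-\min\{b,1/2\}}$. The theorem of \cite{Meyer} does not apply for $b\le2/3$ and gives shorter times for $2/3<b\le1$. For $b>1$, its times are longer than ours.

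Our answer to the second question is not complete. We do not know whether $|\log\eps|^2$ is optimal for vortices of arbitrary shape, or whether it can be replaced by a power of $\eps^{-1}$. Our argument gives no more because the energy controls only a logarithmic moment of each vortex. For amplitudes $\eps^{-\gamma}$ with $\gamma>2$, the defect $\D$ can be of order $|\log\eps|$, and then we obtain only logarithmic times.

\section{Proofs}\label{S3}

We begin by deducing the corollaries from the theorems. For a separated configuration $Y$, let
\[
\varrho(x)=\min\{1,|x-Y_1|,\dots,|x-Y_N|\}.
\]

\begin{proof}[Proof of Corollary \ref{C1}]
The definition of the excess and Chebyshev's inequality give
\[
\int\varrho^2\,d|\omega|\le\Ex(\omega,Y),\qquad\big|\omega(B_{\delta/8}(Y_j))-a_j\big|\lesssim\Ex(\omega,Y).
\]
As $\Omega$ is bounded, we need only consider times $t$ for which $e^{Ct}\eps^2$ is small. By Theorem \ref{T1}, for every $s\le t$ the open ball $B_{\delta/8}(Y_j(s))$ is then charged by some component, and it meets at most one of the supports. By weak continuity, a component that charges the ball at one time does so at nearby times. Its index is therefore constant, and equal to $j$ by \eqref{conc}. Hence $\omega_i(t)$ does not charge the balls with $j\ne i$, so that $|x-Y_i|\lesssim\varrho(x)$ holds $|\omega_i|$-almost everywhere. Since $|\omega_i|\le|\omega|$, the claim follows from Theorem \ref{T1}.
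\end{proof}

We will twice use the following consequence of writing $-\log d=\log_+\frac{2\eps}d-\log_+\frac d{2\eps}-\log2\eps$. If $f\ge0$ and $f^*$ is supported in $\overline{B_\eps(0)}$, then
\begin{equation}\label{split}
\begin{split}
4\pi\big(E(f^*)-E(f)\big)&=\iint\log_+\frac{2\eps}{|x-y|}\,\big(f^*(x)f^*(y)-f(x)f(y)\big)\,dx\,dy\\
&\qquad+\iint\log_+\frac{|x-y|}{2\eps}\,f(x)f(y)\,dx\,dy .
\end{split}
\end{equation}
The first term on the right is nonnegative by the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, because its kernel is nonnegative and radially nonincreasing.

\begin{proof}[Proof of Corollary \ref{C2}]
In the given range of times, $e^{C\kappa(t)}\le\eps^{-C\sqrt c}$. The left-hand side of \eqref{time} is thus $O(\eps^{1-2\alpha-C\sqrt c})$, and the right-hand side of \eqref{sptlong} is $O(\eps^{(1-\alpha)/2-C\sqrt c})$. The first claim follows for small $c$.

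For $f=|\bar\omega_i|$, the last term in \eqref{split} vanishes. For $\lambda\in(0,1]$ we have $\log_+\frac{2\eps}d\le\log\frac2\lambda+\log_+\frac{\lambda\eps}d$. H\"older's inequality and $2-2/p\ge1$ then yield
\[
\D\lesssim\log\frac2\lambda+\lambda\,\eps^{2-2/p}\|\bar\omega\|_{L^p}.
\]
The choice $\lambda^{-1}=1+\eps^{2-2/p}\|\bar\omega\|_{L^p}$ proves \eqref{Dbound}.

Finally, since $\grad_{X_i}\KR\cdot v_i=0$, \eqref{vellong} and \eqref{time} show that $\KR(X(t))$ changes by $O(\eps)$ while $X$ is separated. If $N=1$, then $\KR\to-\infty$ at $\partial\Omega$. If $\Omega=\R^2$ and the signs agree, then $\sum_i|a_i||X_i|^2\le\int|x|^2|\omega|\,dx$, which is conserved because $H_{|x|^2}=0$. An upper bound on $\KR$ then bounds the mutual distances from below. In both cases we can choose $\delta$, depending on $\bar Y$, such that $|\KR(X(t))-\KR(\bar Y)|\le1$ forces all distances to exceed $2\delta$. A continuity argument concludes the proof.
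\end{proof}

We now prepare the proof of Theorem \ref{T1}. Fix $\zeta\in C_c^\infty(B_{\delta/2}(0))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{\delta/4}(0)$. For separated $Y$, set
\[
\zeta_i(x)=\zeta(x-Y_i),\qquad\phi_i(x)=\zeta_i(x)\big(1-|x-Y_i|^2\big),\qquad\Phi=\sum_i\sigma_i\phi_i .
\]
The $\phi_i$ have disjoint supports, and
\begin{equation}\label{Phi}
1-|\Phi|\ge\varrho^2,\qquad0\le1-\sigma_i\Phi(x)\lesssim|x-Y_i|^2 .
\end{equation}
We replace the excess by
\[
F(\omega,Y)=\|\omega\|-\int\Phi\,d\omega+\sum_i\Big|\int\zeta_i\,d\omega-a_i\Big| .
\]
Apart from $\|\omega\|$, which is controlled by \eqref{TV}, this involves only integrals of $\omega$ against test functions.

\begin{lemma}\label{Lequiv}
We have $\int\varrho^2\,d|\omega|\le F(\omega,Y)$ and $F(\omega,Y)\sim\Ex(\omega,Y)$.
\end{lemma}

\begin{proof}
Write $\omega=s|\omega|$ with $s=\pm1$. Then $\|\omega\|-\int\Phi\,d\omega=\int(1-s\Phi)\,d|\omega|$, and the first claim follows from \eqref{Phi}.

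If $\omega=\sum_ja_j\mu_j$ with probability measures $\mu_j$, then
\[
F\le\sum_j|a_j|\int\Big(1-\sigma_j\Phi+(1-\zeta_j)+\sum_{i\ne j}\zeta_i\Big)\,d\mu_j\lesssim\sum_j|a_j|\,W_2(\mu_j,\delta_{Y_j})^2 .
\]
Since $F$ is Lipschitz with respect to the total variation norm, $F\lesssim\Ex$ follows for general $\omega$.

Conversely, let $\nu_i$ be the restriction of the positive part of $\sigma_i\omega$ to $B_{\delta/4}(Y_i)$. The measure $\omega-\sum_i\sigma_i\nu_i$ is concentrated on the set where $1-s\Phi\ge\delta^2/16$, so its norm is $O(F)$. Consequently $\big|\|\nu_i\|-|a_i|\big|\lesssim F$. If $\|\nu_i\|\ge|a_i|$, let $\mu_i=\nu_i/\|\nu_i\|$. Otherwise, let $|a_i|\mu_i=\nu_i+(|a_i|-\|\nu_i\|)\delta_{Y_i}$. In both cases $\|a_i\mu_i-\sigma_i\nu_i\|\lesssim F$ and $|a_i|W_2(\mu_i,\delta_{Y_i})^2\le\int\varrho^2\,d\nu_i\le F$. Hence $\Ex\lesssim F$.
\end{proof}

The next lemma shows that these integrals change at a rate bounded by $F$ itself.

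\begin{lemma}\label{Lrate}
In the setting of Theorem \ref{T1}, let $\phi$ be $\phi_i$ or $\zeta_i$, centered at $Y_i(t)$. Then the right-hand side of \eqref{weak} is $O(F(\omega(t),Y(t)))$.
\end{lemma}

\begin{proof}
We have $\|\omega\|\le\|\bar\omega\|\le1+\sum_j|a_j|$. Let $\omega_j'$ be the restriction of $\omega$ to $B_j=B_{\delta/4}(Y_j)$, and let $\omega'=\sum_j\omega_j'$. By Lemma \ref{Lequiv} and the definition of $F$,
\begin{equation}\label{masses}
\|\omega-\omega'\|+\sum_j|\omega_j'(\Omega)-a_j|\lesssim F .
\end{equation}
The right-hand side of \eqref{weak} is a sum of linear and quadratic expressions in $\omega$ with bounded kernels. We may therefore replace $\omega$ by $\omega'$ at the cost of an error $O(F)$.

On $B_i$ we have $\phi=1-k|x-Y_i|^2$ with $k\in\{0,1\}$, and $\phi=0$ on the other balls. Since $z\cdot K(z)=0$, the kernel $H_\phi$ vanishes on $B_i\times B_i$. It also vanishes on $B_j\times B_l$ for $j,l\ne i$. As $\partial_t\phi=-\dot Y_i\cdot\grad\phi$, what remains is
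\begin{equation}\label{remains}
-2k\int(x-Y_i)\cdot\big(u'(x)-v_i(Y)\big)\,d\omega_i'(x),
\end{equation}
where
\[
u'(x)=-\grad^\perp\bigg(\sum_{j\ne i}G*\omega_j'(x)+\sum_j\int h(x,y)\,d\omega_j'(y)+\psi_0(x)\bigg).
\]
The kernels defining $u'$ are bounded and Lipschitz for $x\in B_i$ and $y\in B_j$. Replacing $x$ by $Y_i$ and $\omega_j'$ by $a_j\delta_{Y_j}$ turns $u'(x)$ into $v_i(Y)$. By \eqref{masses}, therefore,
\[
|u'(x)-v_i(Y)|\lesssim\varrho(x)+\int\varrho\,d|\omega|+F\quad\text{for }x\in B_i .
\]
So \eqref{remains} is bounded by a multiple of $\int\varrho^2\,d|\omega|+(\int\varrho\,d|\omega|)^2+F$. This is $O(F)$ by the Cauchy--Schwarz inequality and Lemma \ref{Lequiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The function $F(t)=F(\omega(t),Y(t))$ is bounded and lower semicontinuous. By \eqref{TV}, \eqref{weak} and Lemma \ref{Lrate}, it satisfies $F(t)\le F(0)+C\int_0^tF(s)\,ds$. Gronwall's inequality and Lemma \ref{Lequiv} give the result.
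\end{proof}

To control supports we need an elementary lemma, which is a variant of the comparison argument in \cite{CFW}.

\begin{lemma}\label{Lmom}
Let $A,U,L>0$, and let $M_0,M_1,\dots$ be nonnegative measurable functions on $[0,T]$ with $M_0\le A$ and
\[
M_n(t)\le n\int_0^t\Big(UM_{n-1}+L\sum_{k=0}^{n-2}M_kM_{n-2-k}\Big)\,ds\quad\text{for }n\ge1 .
\]
Then $M_n(t)\le A\,\theta(t)^n/(n+1)^2$, where $\theta(t)=4Ut+8\sqrt{ALt}$.
\end{lemma}

\begin{proof}
We argue by induction on $n$. From $\frac1{j(n-j)}=\frac1n\big(\frac1j+\frac1{n-j}\big)$ we get $\sum_{j=1}^{n-1}j^{-2}(n-j)^{-2}\le7n^{-2}$. Moreover $\theta'\ge4U+32AL/\theta$. If the claim holds for all indices below $n$, then
\[
M_n(t)\le\frac A{n^2}\int_0^tn\theta^{n-1}\Big(U+\frac{7AL}\theta\Big)\,ds\le\frac{A\,\theta(t)^n}{4n^2}\le\frac{A\,\theta(t)^n}{(n+1)^2}.\qedhere
\]
\end{proof}

The convolution arises as follows. Suppose that on a convex set we have $\grad\phi=ng^{n-1}\xi$, where $0\le g\le1$, $|\grad g|+|\xi|\lesssim\ell^{-1}$ and $|\grad\xi|\lesssim\ell^{-2}$. Write
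\[
\grad\phi(x)-\grad\phi(y)=ng(x)^{n-1}\big(\xi(x)-\xi(y)\big)+n\big(g(x)^{n-1}-g(y)^{n-1}\big)\xi(y)
\]
and factor the difference of powers. This gives, uniformly in $n$,
\begin{equation}\label{kernel}
|H_\phi(x,y)|\lesssim\frac n{\ell^2}\Big(g(x)^{n-1}+\sum_{k=0}^{n-2}g(x)^kg(y)^{n-2-k}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $0<\ell\le\delta/4$. Choose smooth functions $0\le\chi_i\le1$ that equal $1$ on $S_i$, are supported in the $\ell$-neighborhood of $S_i$, and satisfy $|\grad^k\chi_i|\lesssim\ell^{-k}$ for $k=1,2$. Set
\[
g=1-\sum_i\chi_i,\qquad\Phi_n=\sum_i\sigma_i\big(1-(1-\chi_i)^n\big),\qquad M_n=\|\omega\|-\int\Phi_n\,d\omega,
\]
with $\Phi_0=0$. Then $|\Phi_n|=1-g^n$, so that $M_n\ge\int g^n\,d|\omega|$. For $n\ge1$ we have $\Phi_n=\sigma_i$ on $S_i$, hence $M_n(0)=0$. Also $\grad\Phi_n=ng^{n-1}\xi$ with $\xi=\sum_i\sigma_i\grad\chi_i$, and $|u^b|\lesssim1$ on the support of $\xi$.

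By \eqref{TV}, \eqref{weak} and \eqref{kernel}, the hypothesis of Lemma \ref{Lmom} holds with $A=\|\bar\omega\|=\sum_i|a_i|$ and $U,L\sim\ell^{-2}$. Thus $\theta(t)\lesssim t/\ell^2+\sqrt t/\ell$. Given $t>0$, we take $\ell=C\sqrt t$ with $C$ so large that $\theta(t)<1$. This is allowed for $t\le T_0:=(\delta/4C)^2$. It follows that $M_n(t)\to0$ as $n\to\infty$.

Write $\omega=s|\omega|$, so that $M_n=\int(1-s\Phi_n)\,d|\omega|$. The integrand is nonnegative. It is at least $1$ outside the $\ell$-neighborhoods of the $S_i$, and also at those points of the $i$th neighborhood where $s\ne\sigma_i$. These sets do not depend on $n$, so they are $|\omega(t)|$-null. This proves the claims on supports and signs.

Finally, let $\chi$ be a cutoff that equals $1$ near the closed $\delta/4$-neighborhood of $S_i$ and is supported in its $\delta/2$-neighborhood. Then $\omega_i=\chi\omega$ is weakly continuous. Its mass is constant by \eqref{weak}, because $\grad\chi=0$ on $\spt\omega(t)$ for $t\le T_0$.
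\end{proof}

It remains to prove Theorem \ref{T3}. We work in coordinates attached to the centers and set
\[
\mu_i(t,z)=\frac{\omega_i(t,X_i(t)+z)}{a_i},\qquad I=\sum_i\int|z|^2\,d\mu_i,\qquad P=\sum_i\int|z|\,d\mu_i .
\]
The $\mu_i$ are probability measures with mean zero. Let $c_0\in(0,1)$ be a small constant, depending only on $\Omega$, $\delta$, the $a_i$ and the $\gamma_m$. Let $J$ and $r$ be numbers with
\begin{equation}\label{param}
N\eps^2\le J,\qquad(1+T)J\le c_0r^4,\qquad(1+T)r^2\le c_0 .
\end{equation}
For small $c_0$ we have $2r\le\delta/4$ and $\eps\le r^2\le r/4$. Hence $I(0)\le N\eps^2\le J$, and $\mu_i(0)$ is supported in $\{|z|\le r/2\}$.

In Lemmas \ref{Lfar} to \ref{Lspt} we consider an interval $[0,T']\subset[0,T]$ on which $X$ is separated and
\begin{equation}\label{boot}
I\le2J,\qquad\spt\mu_i\subset\{|z|\le2r\}\quad\text{for all }i.
\end{equation}
The implicit constants will not depend on $J$, $r$, $T$ or $c_0$.

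We first describe the velocity seen by a vortex. Let
\[
V_i(t,z)=\Psi_i(X_i+z;X)-\Psi_i(X_i;X)-\grad_x\Psi_i(X_i;X)\cdot z .
\]

\begin{lemma}\label{Lfar}
We have $|\dot X_i-v_i(X)|\lesssim I$. The density $\mu_i$ is transported by the velocity $a_iK*\mu_i-\grad^\perp V_i+e_i$, where $|e_i|\lesssim I$ for $|z|\le\delta/4$.
\end{lemma}

\begin{proof}
Let $F_i=u-K*\omega_i$. For $|x-X_i|\le\delta/4$, this field is obtained by integrating kernels with bounded derivatives against the $\omega_j$. We expand them to second order about the $X_j$. The first moments vanish, so $F_i(x)=-\grad^\perp\Psi_i(x;X)+O(I)$. Since $K$ is odd, $\dot X_i=\int F_i(X_i+z)\,d\mu_i$, and another such expansion gives $\dot X_i=v_i(X)+O(I)$. Therefore $F_i(X_i+z)-\dot X_i=-\grad^\perp V_i(z)+O(I)$.
\end{proof}

As in \cite{Meyer}, we replace $|z|^2$ by a function that is constant on the streamlines of the point vortex flow:
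\[
q_i(t,z)=|z|^2\exp\Big(-\frac{4\pi}{a_i}V_i(t,z)\Big)=\exp\Big(-\frac{4\pi}{a_i}\big(a_iG(z)+V_i(t,z)\big)\Big).
\]
The second expression shows that
\begin{equation}\label{ortho}
\grad q_i\cdot\big(a_iK-\grad^\perp V_i\big)=0 .
\end{equation}
The function $V_i$ vanishes to second order at $z=0$. It depends on time only through $X$, and $|\dot X|\lesssim1$. Hence, with $\tilde q_i=q_i-|z|^2$,
\begin{equation}\label{qest}
|\grad^k\tilde q_i|\lesssim|z|^{4-k}\quad(k=0,1,2),\qquad|\partial_tq_i|\lesssim|z|^4
\end{equation}
for $|z|\le\delta/4$. In particular, $\frac12|z|^2\le q_i\le2|z|^2$ for $|z|\le2r$ if $c_0$ is small.

The next lemma is the key to times beyond $|\log\eps|$. It makes no assumption on the shape of the vortices.

\begin{lemma}\label{Lavg}
The quantity $\tilde I=\sum_i\int q_i\,d\mu_i$ satisfies $\frac12I\le\tilde I\le2I$ and
\[
\Big|\frac{d}{dt}\tilde I\Big|\lesssim P^2+r^2I .
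\]
\end{lemma}

\begin{proof}
We drop the index $i$. By Lemma \ref{Lfar} and \eqref{ortho},
\[
\frac d{dt}\int q\,d\mu=\int\big(\partial_tq+e\cdot\grad q\big)\,d\mu+a\int\grad q\cdot(K*\mu-K)\,d\mu .
\]
The first integral is $O(r^2I+I^{3/2})$, and $I^{1/2}\lesssim r^2$ by \eqref{param} and \eqref{boot}. Since $\mu$ has mass one, symmetrization turns the second integral into $\frac12\iint S_q\,d\mu\,d\mu$, where
\[
S_q(z,w)=\big(\grad q(z)-\grad q(w)\big)\cdot K(z-w)-\grad q(z)\cdot K(z)-\grad q(w)\cdot K(w).
\]
This kernel is linear in $q$ and vanishes for the function $|z|^2$, so $S_q=S_{\tilde q}$. It suffices to show that
\begin{equation}\label{Sbound}
|S_{\tilde q}(z,w)|\lesssim|z|\,|w| .
\end{equation}
By symmetry we may assume $|w|\le|z|$. If $|w|\ge|z|/2$, each of the three terms is $O(|z|^2)$ by \eqref{qest}, which gives \eqref{Sbound}. If $|w|\le|z|/2$, we regroup the terms as
\[
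S_{\tilde q}(z,w)=\grad\tilde q(z)\cdot\big(K(z-w)-K(z)\big)-\grad\tilde q(w)\cdot\big(K(z-w)+K(w)\big).
\]
The first is $O(|z|^3|w|/|z|^2)$ and the second is $O(|w|^3/|w|)$, so \eqref{Sbound} holds again.
\end{proof}

The trivial bound $P^2\le NI$ leads to exponential growth. Conservation of energy gives a better one.

\begin{lemma}\label{Len}
For every $\lambda>0$,
\[
P^2\lesssim\eps^2e^{2\lambda}+\frac1\lambda\Big(\D+\frac1{1+T}\Big)I .
\]
\end{lemma}

\begin{proof}
Consider the energy
\[
\mathcal H=\frac12\iint\big(G(x-y)+h(x,y)\big)\,d\omega\,d\omega+\int\psi_0\,d\omega .
\]
On $[0,T']$, the field $u\omega$ is bounded in $L^2$ and supported in a compact subset of $\Omega$. Thus $\omega$ is Lipschitz in time with values in $H^{-1}$, and $\frac d{dt}\mathcal H=\int\omega\,u\cdot\grad\psi\,dx=0$.

Expanding the smooth kernels about the centers, as in Lemma \ref{Lfar}, we find
\[
\mathcal H=\sum_iE(\omega_i)+\KR(X)+O(I).
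\]
Since $\grad_{X_i}\KR\cdot v_i=0$, Lemma \ref{Lfar} also gives $|\frac d{dt}\KR(X)|\lesssim I$. So $\sum_iE(\omega_i)$ changes by $O((1+T)J)$ on $[0,T']$, and $(1+T)J\le(1+T)^{-1}$ by \eqref{param}. As $|\omega_i(t)|^*=|\bar\omega_i|^*$, we obtain
\[
\sum_i\Big(E(|\omega_i(t)|^*)-E(\omega_i(t))\Big)\lesssim\D+\frac1{1+T}.
\]
This rearrangement is supported in $\overline{B_\eps(0)}$, so \eqref{split} applies to $f=|\omega_i(t)|$. Together with Chebyshev's inequality, it yields
\[
m_i:=(\mu_i\otimes\mu_i)\big(\{|z-w|>2\eps e^\lambda\}\big)\lesssim\frac1\lambda\Big(\D+\frac1{1+T}\Big).
\]
Finally, $\mu_i$ has mean zero, so the Jensen and Cauchy--Schwarz inequalities give
\[
\int|z|\,d\mu_i\le\iint|z-w|\,d\mu_i\,d\mu_i\le2\eps e^\lambda+\sqrt{2I\,m_i}.\qedhere
\]
\end{proof}

The last lemma improves the bound on the supports in \eqref{boot}.

\begin{lemma}\label{Lspt}
If $c_0$ is small enough, then $\spt\mu_i\subset\{|z|\le\sqrt2\,r\}$ on $[0,T']$.
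\end{lemma}

\begin{proof}
We drop the index $i$ again. Fix a smooth function $0\le\eta\le1$ with $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$, and let $g=\eta(q/r^2)$ for $|z|\le2r$. Then $g=0$ for $|z|\le r/2$ and $g=1$ for $|z|\ge\sqrt2\,r$. By \eqref{qest}, $|\grad^kg|\lesssim r^{-k}$ for $k=1,2$, and $|\partial_tg|\lesssim r^2$. Moreover, \eqref{ortho} holds with $g$ in place of $q$.

Split $\mu=\mu^{\rm in}+\mu^{\rm out}$, where $\mu^{\rm in}$ is the restriction to $\{|z|\le r/4\}$. Then $\|\mu^{\rm out}\|\le A:=32J/r^2$ and $|\int w\,d\mu^{\rm in}|=|\int w\,d\mu^{\rm out}|\lesssim J/r$. A second order expansion of $K(z-w)$ in $w$ therefore gives
\begin{equation}\label{core}
|K*\mu^{\rm in}(z)-K(z)|\lesssim\frac J{r^3}\quad\text{for }|z|\ge\frac r2 .
\end{equation}

Let $M_n=\int g^n\,d\mu^{\rm out}$, so that $M_0\le A$. For $n\ge1$ we have $M_n=\int g^n\,d\mu$ and $M_n(0)=0$. By Lemma \ref{Lfar} and \eqref{ortho},
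\begin{align*}
\frac d{dt}M_n&=n\int g^{n-1}\Big(\partial_tg+\grad g\cdot\big(e+aK*\mu^{\rm in}-aK\big)\Big)\,d\mu^{\rm out}\\
&\qquad+a\iint H_{g^n}\,d\mu^{\rm out}\,d\mu^{\rm out}.
\end{align*}
We use \eqref{core} in the first term, and \eqref{kernel} with $\xi=\grad g$ and $\ell=r$ in the second. This gives
\[
\frac d{dt}M_n\lesssim n\Big(r^2+\frac J{r^4}\Big)M_{n-1}+\frac n{r^2}\sum_{k=0}^{n-2}M_kM_{n-2-k}.
\]
Lemma \ref{Lmom} applies, and by \eqref{param},
\[
\theta(T)\lesssim r^2T+\frac{JT}{r^4}+\sqrt{\frac{JT}{r^4}}\lesssim\sqrt{c_0}.
\]
For small $c_0$ we conclude that $M_n\to0$ as $n\to\infty$. Hence $\mu(\{g=1\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The hypotheses are inherited by smaller values of $T$, so it suffices to prove the estimates at $t=T$. With $c_0$ fixed as above and a constant $C_1\ge N$ to be chosen, let
\[
J=C_1\eps^2(1+T)e^{C_1\kappa(T)},\qquad r^4=\frac{(1+T)J}{c_0}.
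\]
The first two conditions in \eqref{param} hold by construction. The third follows from \eqref{time} if $C$ is large in terms of $C_1$ and $c_0$.

Let $[0,T']\subset[0,T]$ be the largest interval on which \eqref{boot} holds. Lemmas \ref{Lavg} and \ref{Len} and Gronwall's inequality show that, on this interval,
\[
I\lesssim\eps^2\big(1+Te^{2\lambda}\big)\exp\Big(C'\Big(r^2T+\frac{\D T+1}\lambda\Big)\Big)\quad\text{for every }\lambda>0.
\]
We have $r^2T\le1$, and we choose $\lambda=1+\sqrt{\D T}$. This gives $I\lesssim\eps^2(1+T)e^{C''\sqrt{\D T}}$. Using $P^2\le NI$ in place of Lemma \ref{Len}, we also have $I\lesssim\eps^2e^{C''T}$. None of these constants depends on $C_1$, so we can fix $C_1$ such that $I\le J$ on $[0,T']$.

Together with Lemma \ref{Lspt}, this strictly improves both bounds in \eqref{boot}. The velocity of the given solution is bounded on $[0,T]$, so $I$ is continuous and the supports spread at a finite speed. Hence $T'=T$. Now \eqref{W2long} follows from $I\le J$, \eqref{sptlong} from Lemma \ref{Lspt}, and \eqref{vellong} from Lemma \ref{Lfar}.
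\end{proof}

\end{document}
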